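\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Ga}{\Gamma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CAT}{\mathrm{CAT}}

\title{Actions on $\CAT(-1)$ spaces with critical exponent less than $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated discrete group of isometries of a proper $\CAT(-1)$ space is geometrically finite if its critical exponent is less than $2$ and its finite subgroups have bounded order. The Hausdorff dimension of the whole limit set then equals the critical exponent. The constant $2$ is optimal for geometric finiteness, and the condition on finite subgroups is necessary for it. This proves a conjecture of Kapovich on Kleinian groups in all dimensions and answers a question of Liu and Wang. The same method shows that hyperbolic groups of conformal dimension less than $2$ are locally quasiconvex.
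\end{abstract}

\maketitle

\section{Introduction}

Consider a discrete group $\Ga$ of isometries of a proper $\CAT(-1)$ space $(X,d)$, and a point $o\in X$. The Poincar\'e series and the critical exponent of $\Ga$ are
\[
P_\Ga(s,o)=\sum_{\gamma\in\Ga}e^{-sd(o,\gamma o)},
\qquad
\delta(\Ga)=\inf\{s>0:P_\Ga(s,o)<\infty\}.
\]
Let $\Ga$ be finitely generated and non-elementary. Liu and Wang \cite{LW26} proved that if $P_\Ga(\alpha,o)<\infty$ for some $\alpha\le1$, then the limit set $\Lambda(\Ga)$ has zero $\alpha$-dimensional Hausdorff measure. They deduced that $\Ga$ is geometrically finite if it is torsion-free and $\delta(\Ga)<1$, and they asked for the sharp constant in this last statement. Our main theorem shows that it is $2$.

\begin{theorem}\label{thm:main}
Let $X$ be a proper $\CAT(-1)$ space, and let $\Ga<\Isom(X)$ be a finitely generated, non-elementary discrete group whose finite subgroups have bounded order. If
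\[
\delta(\Ga)<2,
\]
then $\Ga$ is geometrically finite. Moreover, $\mathcal H^\alpha(\Lambda(\Ga))=0$ for every $\alpha>0$ with $P_\Ga(\alpha,o)<\infty$, and
\[
\dim_{\mathcal H}\Lambda(\Ga)=\delta(\Ga).
\]
\end{theorem}

\begin{remark}
The fiber group of a closed hyperbolic $3$-manifold that fibers over the circle \cite{Jorgensen} is finitely generated, torsion-free and geometrically infinite, and its critical exponent is $2$. So the bound is optimal, already for $X=\HH^3$.
\end{remark}

The hypothesis on finite subgroups holds for all virtually torsion-free groups. Our second theorem shows that it is forced by the conclusion, and describes the groups that occur.

\begin{theorem}\label{thm:structure}
Let $X$ be a proper $\CAT(-1)$ space, and let $\Ga<\Isom(X)$ be a finitely generated, non-elementary discrete group with $\delta(\Ga)<2$. Then $\Ga$ is geometrically finite if and only if its finite subgroups have bounded order. In that case $\Ga$ is hyperbolic relative to finitely many virtually abelian subgroups of rank at most $3$, and every finitely generated subgroup of $\Ga$ is geometrically finite and finitely presented.
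\end{theorem}

For real hyperbolic space we obtain \cite[Conjecture 10.17]{KapSurvey}, which is left open in \cite{LW26}.

\begin{corollary}[Kapovich's conjecture]\label{cor:Kap}
For every $n\geq 2$, a finitely generated discrete subgroup $\Ga<\Isom(\HH^n)$ with $\delta(\Ga)<2$ is geometrically finite.
\end{corollary}

\begin{proof}
Elementary groups are geometrically finite. By Selberg's lemma $\Ga$ is virtually torsion-free, so Theorem \ref{thm:main} covers the remaining cases.
\end{proof}

The same proof works in every rank one symmetric space of curvature at most $-1$. The central step of our argument uses only Gromov hyperbolicity, and it has a second application.

\begin{theorem}\label{thm:confdim}
Let $G$ be a non-elementary hyperbolic group whose boundary has Ahlfors regular conformal dimension less than $2$. Then every finitely generated subgroup of $G$ is quasiconvex. In particular, $G$ is coherent.
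\end{theorem}

Fibered hyperbolic $3$-manifolds show that this bound is optimal as well.

The closest earlier results are the following.
\begin{enumerate}
\item[$\bullet$] For $n=3$, Corollary \ref{cor:Kap} follows from the work of Bishop and Jones \cite{BJ} together with the tameness theorem. Our proof does not use $3$-manifold topology.
\item[$\bullet$] Kapovich \cite{KapHom} bounded the homological dimension of a Kleinian group, relative to its cusps, by $\delta(\Ga)+1$.
\item[$\bullet$] Before \cite{LW26}, Liu and Wang \cite{LW23} proved convex cocompactness for finitely generated Kleinian groups of sufficiently small critical exponent.
\item[$\bullet$] Hou \cite{Hou} extended the geometric finiteness theorem of \cite{LW26} to accessible groups, again for $\delta(\Ga)<1$.
\end{enumerate}

\subsection*{The role of the exponent $2$}
The starting point of \cite{LW26} is that the Poincar\'e series at $\alpha$ bounds the $\alpha$-energy of a map from the Cayley graph to the limit set. For $\alpha\le 1$ this disconnects the limit set. No such conclusion is available for $\delta(\Ga)\geq1$, where surface groups appear. We use the $2$-energy instead. Lipschitz functions for a visual metric then give $\ell^2$-cocycles on $\Ga$, as in the work of Bourdon and Pajot \cite{BP} on $\ell^p$-cohomology. The von Neumann dimension of the space of these cocycles is at most the number of generators. We show that a thick part of the convex core that goes off to infinity would produce too many independent cocycles.

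This scheme is modelled on the finiteness theorems of Ahlfors \cite{Ahlfors} and Sullivan \cite{Sullivan}. A different use of $L^2$-invariants to bound the size of limit sets is due to Bowen \cite{Bowen}. Since $X$ has no lower curvature bound, we also need a Margulis lemma. We derive one from the bound on $\delta(\Ga)$ and the theorem of Breuillard, Green and Tao \cite{BGT}. The idea of combining their theorem with an entropy bound is due to Besson, Courtois, Gallot and Sambusetti \cite{BCGS}.

Two cases remain open. First, the measure statement of \cite{LW26} for $\alpha\leq 1$ allows arbitrary torsion, whereas ours does not. Second, we say nothing about the endpoint $\alpha=2$, where the measure statement would contain the Ahlfors measure conjecture for $\HH^3$ (now a theorem).

\begin{question}
Let $\Ga$ be a finitely generated discrete group of isometries of a proper $\CAT(-1)$ space. If $\delta(\Ga)<2$, must the finite subgroups of $\Ga$ have bounded order? If $P_\Ga(2,o)<\infty$, must $\mathcal H^2(\Lambda(\Ga))$ vanish?
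\end{question}

\section{$\CAT(-1)$ geometry}\label{sec:geometry}

\subsection{Gromov products}
We write $(y,z)_x=\frac12\bigl(d(x,y)+d(x,z)-d(y,z)\bigr)$. This quantity is $1$-Lipschitz in each variable, and it does not increase when $y$ or $z$ moves towards $x$ along a geodesic. In a proper geodesic Gromov hyperbolic space there is a constant $D\geq1$ with the following properties \cite[Chapter III.H]{BH}. For $\CAT(-1)$ spaces $D$ is universal.
\begin{enumerate}
\item[(H1)] Each side of a geodesic triangle, possibly with ideal vertices, lies in the $D$-neighborhood of the other two.
\item[(H2)] $(y,z)_x\le d(x,[y,z])\le (y,z)_x+D$.
\item[(H3)] $(y,z)_x\ge\min\{(y,u)_x,(u,z)_x\}-D$.
\item[(H4)] If $0\le t\le (y,z)_x$, the points of $[x,y]$ and $[x,z]$ at distance $t$ from $x$ are at most $D$ apart.
\end{enumerate}
We record the usual local-to-global principle with explicit constants.

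\begin{lemma}\label{lem:chain}
Suppose that $z_0,\dots,z_n$ satisfy $d(z_{k-1},z_k)\ge 12D$ for $0<k\le n$ and $(z_{k-1},z_{k+1})_{z_k}\le4D$ for $0<k<n$. Then every $z_k$ lies within $7D$ of $[z_0,z_n]$.
\end{lemma}

\begin{proof}
We show by induction that $(z_0,z_{k-1})_{z_k}\ge7D$ and $(z_0,z_{k+1})_{z_k}\le5D$ for $0<k<n$. The first inequality follows from the identity
\[
(z_0,z_{k-1})_{z_k}=d(z_{k-1},z_k)-(z_0,z_k)_{z_{k-1}},
\]
and the second follows from the first by (H3). By symmetry $(z_{k+1},z_n)_{z_k}\ge7D$. Hence $(z_0,z_n)_{z_k}\le6D$ by (H3), and (H2) applies.
\end{proof}

Now let $X$ be a proper $\CAT(-1)$ space. The Gromov product extends continuously to $X\cup\partial_\infty X$. Hausdorff measures on $\partial_\infty X$ are taken for Bourdon's metric $\rho_o(\xi,\eta)=e^{-(\xi,\eta)_o}$. Nica and \v Spakula \cite[Theorem 5.1]{NS} proved that the triangle inequality also holds inside $X$:
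\begin{equation}\label{eq:strong}
e^{-(y,z)_x}\le e^{-(y,u)_x}+e^{-(u,z)_x}\qquad(x,y,z,u\in X).
\end{equation}
We denote by $c_\xi$ the ray from $o$ to $\xi$. Two rays with the same endpoint can be parametrized so that their distance tends to $0$. If an isometry $h$ fixes $\xi$, then $d(y,hy)$ is convex and bounded along any ray towards $\xi$, so it is non-increasing along that ray.

\subsection{Limit sets and geometric finiteness}
A discrete group $H<\Isom(X)$ is \emph{elementary} if its limit set $\Lambda(H)$ has at most two points. A non-elementary group contains a free group of rank two and has no finite orbit in $\partial_\infty X$. An infinite elementary group either has one limit point, or acts properly and cocompactly on the line joining its two limit points. In both cases,
\begin{equation}\label{eq:elementary}
\Lambda(H')=\Lambda(H)\quad\text{for every infinite subgroup $H'$ of an elementary group $H$.}
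\end{equation}

A point $\xi\in\Lambda(\Ga)$ is \emph{conical} if $d(c_\xi(t),\Ga o)$ does not tend to infinity with $t$. It is \emph{bounded parabolic} if its stabilizer is infinite, fixes no other limit point, and acts cocompactly on $\Lambda(\Ga)\setminus\{\xi\}$. We use the same definition of geometric finiteness as \cite{LW26}. In $\HH^n$ it agrees with the classical ones \cite{Bow95}.

\begin{definition}
The group $\Ga$ is \emph{geometrically finite} if each of its limit points is conical or bounded parabolic.
\end{definition}

The Bishop--Jones theorem, in the form \cite[Theorem 1.2.1]{DSU}, says that for non-elementary $\Ga$ the set $\Lambda_c(\Ga)$ of conical points has Hausdorff dimension $\delta(\Ga)$.

\section{Proof of Theorem \ref{thm:main}}

\subsection{A dimension inequality}
Let $\Ga$ be a group with a finite symmetric generating set $S$. The proof of the next lemma is a standard von Neumann dimension count; see \cite[Chapter 1]{Luck}.

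\begin{lemma}\label{lem:dimension}
Let $u_1,\dots,u_N:\Ga\to\R$ satisfy $\sum_{\gamma}|u_i(\gamma s)-u_i(\gamma)|^2<\infty$ for all $i$ and all $s\in S$. Given $g_j,h_j\in\Ga$ for $1\le j\le N$, define $\beta_j\in\ell^2(\{1,\dots,N\}\times\Ga)$ by
\[
\beta_j(i,\gamma)=u_i(\gamma h_j)-u_i(\gamma g_j).
\]
If no $\beta_j$ is zero, then
\begin{equation}\label{eq:dimension}
\sum_{j=1}^N\frac{\beta_j(j,1)^2}{\|\beta_j\|^2}\le|S|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Ga$ act unitarily by $(R_gv)(i,\gamma)=v(i,\gamma g)$, and put $v_s(i,\gamma)=u_i(\gamma s)-u_i(\gamma)$. Writing $g_j^{-1}h_j$ as a word in $S$ expresses $\beta_j$ as a finite sum of vectors $R_gv_s$. We prove \eqref{eq:dimension} for arbitrary $\ell^2$-vectors $v_s$ and arbitrary nonzero finite sums $\beta_j$ of this form. By continuity we may assume that the $v_s$ have finite support.

Denote the standard basis vectors by $e_{s,g}$ and $e_{j,g}$. The formula $Te_{s,g}=R_{g^{-1}}v_s$ defines a bounded equivariant operator
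\[
T:\ell^2(S\times\Ga)\to\ell^2(\{1,\dots,N\}\times\Ga)
\]
whose range contains every $\beta_j$. The partial isometry $W$ in the polar decomposition of $T$ is equivariant, and $WW^*$ is the projection onto the closure of the range of $T$. Thus
\[
|\beta_j(j,1)|=|\langle W^*\beta_j,W^*e_{j,1}\rangle|\le\|\beta_j\|\,\|W^*e_{j,1}\|.
\]
Finally, equivariance gives
\[
\sum_j\|W^*e_{j,1}\|^2=\sum_{j,s,g}\langle e_{j,1},We_{s,g}\rangle^2
=\sum_{j,s,g}\langle e_{j,g^{-1}},We_{s,1}\rangle^2=\sum_s\|We_{s,1}\|^2\le|S|.\qedhere
\]
\end{proof}

\subsection{A cocompactness criterion}\label{sec:criterion}
In this subsection $X$ is any proper geodesic Gromov hyperbolic space, and $\Ga=\langle S\rangle$ acts properly on $X$ by isometries. Let $Y$ be the union of all geodesic segments with both endpoints in $\Ga o$.

Put $\bar d(y,y')=d(y,\Ga y')$, which is a pseudometric on $X$. A segment $[y,y']$ is \emph{minimizing} if $d(y,y')=\bar d(y,y')$. By the triangle inequality for $\bar d$, subsegments of minimizing segments are minimizing.

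\begin{lemma}\label{lem:loop}
Let $x\in Y$ with $\bar d(x,o)\geq3D$. There are $a,b\in\Ga o$ with $(a,b)_x\le2D$ that are joined by a path made of three minimizing segments, one segment of length at most $3D$, and one segment of length at most $1$.
\end{lemma}

\begin{proof}
Let $a$ be a point of $\Ga o$ nearest to $x$. The point $x$ lies on a geodesic between two points of $\Ga o$. By (H3), one of these, say $e$, satisfies $(a,e)_x\le D$. Subdivide $[x,e]$ by points $x=z_0,\dots,z_n=e$ with steps of length at most $1$. Let $a_k$ be a point of $\Ga o$ nearest to $z_k$, with $a_0=a$; note that $a_n=e$.

Let $k$ be the least index with $(a,a_k)_x\le2D$, and set $b=a_k$. We have $k\ge1$ because $(a,a)_x\ge3D$. Since $(a,a_{k-1})_x>2D$ and $(a,z_{k-1})_x\le D$, (H3) gives $(a_{k-1},z_{k-1})_x\le2D$. So the minimizing segment $[z_{k-1},a_{k-1}]$ contains a point $x'$ with $d(x,x')\le3D$. The required path is
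\[
[a,x]\cup[x,x']\cup[x',z_{k-1}]\cup[z_{k-1},z_k]\cup[z_k,b].\qedhere
\]
\end{proof}

For any function $f:X\to\R$ we define
\[
d_f(y,y')=\Bigl(\sum_{\gamma\in\Ga}|f(\gamma y)-f(\gamma y')|^2\Bigr)^{1/2}\in[0,\infty].
\]
This satisfies the triangle inequality. Given $C,\kappa>0$, we call $f$ a \emph{$(C,\kappa)$-test function centered at $x$} if
\begin{equation}\label{eq:test}
d_f(y,y')\le Ce^{-\kappa\bar d(x,y)}\qquad\text{whenever }d(y,y')\le1.
\end{equation}

\begin{proposition}\label{prop:criterion}
Let $Z\subset Y$. Suppose that there are $C,\kappa,R_0>0$ with the following property. For every $x\in Z$ with $\bar d(x,o)\ge R_0$ and all $a,b\in\Ga o$ with $(a,b)_x\le2D$, some $(C,\kappa)$-test function $f$ centered at $x$ satisfies $f(b)-f(a)\ge1$. Then $Z$ lies in a bounded neighborhood of $\Ga o$.
\end{proposition}

\begin{proof}
All test functions below have the constants $(C,\kappa)$. We begin with two estimates.

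First, let $f$ be a test function with any center $x$, and let $y_0,y_1,\dots$ be the points of a minimizing segment at distances $0,1,\dots$ from its initial point. Choose $k_0$ to minimize $\bar d(x,y_k)$. Then $|k-k_0|=\bar d(y_k,y_{k_0})\le2\bar d(x,y_k)$ for all $k$. Summing \eqref{eq:test} along the segment, we find that its endpoints are at $d_f$-distance at most $2C/(1-e^{-\kappa/2})$. Hence there is $C_1=C_1(C,\kappa,D)$ such that
\begin{equation}\label{eq:uniform}
d_f(a,b)\le C_1
\end{equation}
for every test function $f$ and every pair $a,b$ provided by Lemma \ref{lem:loop}.

Second, fix $y,y'\in X$ and sum \eqref{eq:test} along $[y,y']$. This shows that $d_f(y,y')$ is finite, and that it tends to $0$ uniformly as the distance from the center of $f$ to $\Ga o$ tends to infinity.

Suppose now that $\bar d(\cdot,o)$ is unbounded on $Z$. We choose $x_i\in Z$, $a_i,b_i\in\Ga o$ and $f_i$ inductively for $i\ge1$. Take $x_i$ with $\bar d(x_i,o)\ge\max\{R_0,3D\}$ so large that every test function $f$ centered at $x_i$ satisfies
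\begin{equation}\label{eq:small}
d_f(a_j,b_j)\le4^{-i}\qquad\text{for all }j<i.
\end{equation}
Let $a_i,b_i$ be given by Lemma \ref{lem:loop} for $x_i$. Let $f_i$ be a test function centered at $x_i$ with $f_i(b_i)-f_i(a_i)\ge1$.

Write $a_j=g_jo$ and $b_j=h_jo$, and apply Lemma \ref{lem:dimension} to $u_i(\gamma)=2^if_i(\gamma o)$ for $1\le i\le N$. Its hypothesis holds because $d_{f_i}(o,so)<\infty$. We have $\beta_j(j,1)\ge2^j$. By \eqref{eq:uniform} and \eqref{eq:small},
\[
\|\beta_j\|^2=\sum_{i=1}^N4^id_{f_i}(a_j,b_j)^2\le C_1^2\sum_{i\le j}4^i+\sum_{i>j}4^{-i}\le4^j(2C_1^2+1).
\]
Therefore $N\le|S|(2C_1^2+1)$ for every $N$, which is absurd.
\end{proof}

\subsection{Uniform orbit counting}
For the rest of this section, $X$ and $\Ga$ are as in Theorem \ref{thm:main}. Write $\delta=\delta(\Ga)$ and fix $\sigma,\theta$ with
\[
\delta<\sigma<2\theta<2.
\]
To construct test functions we need to count orbit points uniformly in the base points. The count depends on how thin the quotient is near those points, which we measure as follows. Put $r_0=36D$ and
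\[
m(z)=\#\{\gamma\in\Ga:d(z,\gamma z)\le r_0\},\qquad
w(x)=\sup_{z\in X}\,m(z)^{1/2}e^{-\sigma d(x,z)}.
\]
The supremum is finite, because $\sigma>\delta$ and $m(z)\le\#\{\gamma:d(x,\gamma x)\le2d(x,z)+r_0\}$. The function $w\ge1$ is $\Ga$-invariant, and $\log w$ is $\sigma$-Lipschitz.

\begin{proposition}\label{prop:count}
There is a constant $C_0$ such that for all $x,y\in X$ and $R\ge0$,
\[
\#\{\gamma\in\Ga:d(x,\gamma y)\le R\}\le C_0\,w(x)w(y)e^{\sigma R}.
\]
\end{proposition}

\begin{proof}
It suffices to bound the size of $A=\{\gamma:\ell\le d(x,\gamma y)<\ell+1\}$ by a constant times $w(x)w(y)e^{\sigma\ell}$, for each integer $\ell\ge0$. We assume that $A\neq\emptyset$. The plan is to remove the initial and final parts shared by most of the segments $[x,\gamma y]$, and to concatenate what remains.

For $u,v\in A$ and integers $i,j\ge0$ with $i+j\le\ell$, set
\[
A(u,v,i,j)=\{\gamma\in A:(\gamma y,uy)_x\ge i,\ (\gamma^{-1}x,v^{-1}x)_y\ge j\}.
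\]
Let $\varphi(t)=1+1/(t+1)$, and choose $(u,v,i,j)$ to maximize
\[
\varphi(\ell-i-j)\,|A(u,v,i,j)|.
\]
Put $B=A(u,v,i,j)$ and $\lambda=\ell-i-j$. Comparison with $i=j=0$ gives $|A|\le2|B|$. Let $p\in[x,uy]$ be at distance $i$ from $x$, and let $q\in[y,v^{-1}x]$ be at distance $j$ from $y$. Since $(m(p)m(q))^{1/2}\le w(x)w(y)e^{\sigma(i+j)}$, it is enough to prove
\begin{equation}\label{eq:goal}
|B|\le Ce^{\sigma\lambda}\bigl(m(p)m(q)\bigr)^{1/2}
\end{equation}
with $C$ depending only on $\sigma,\delta,D$.

Let $\gamma\in B$. By (H4), $p$ is within $D$ of the point of $[x,\gamma y]$ at distance $i$ from $x$. Likewise $\gamma q$ is within $D$ of the point $q_\gamma\in[x,\gamma y]$ at distance $j$ from $\gamma y$. Hence
\begin{equation}\label{eq:length}
|d(p,\gamma q)-\lambda|\le3D\qquad(\gamma\in B).
\end{equation}
If $\lambda<15D$, then all the points $\gamma q$ with $\gamma\in B$ are within $18D$ of $p$, so $|B|\le m(q)$. Symmetrically $|B|\le m(p)$, and \eqref{eq:goal} follows. From now on $\lambda\ge15D$.

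Let $\gamma,\gamma'\in B$ satisfy $(\gamma y,\gamma'y)_x<i+1$, and put $t=d(x,q_\gamma)$ and $t'=d(x,q_{\gamma'})$. Then
\[
d(q_\gamma,q_{\gamma'})\ge t+t'-2i-2,\quad d(p,q_\gamma)\le t-i+D,\quad d(p,q_{\gamma'})\le t'-i+D.
\]
So $(q_\gamma,q_{\gamma'})_p\le D+1$. This proves the first of the following implications, and the second is symmetric:
\begin{equation}\label{eq:corner}
\begin{aligned}
(\gamma y,\gamma'y)_x<i+1&\ \Longrightarrow\ (\gamma q,\gamma'q)_p\le4D,\\
(\gamma^{-1}x,\gamma'^{-1}x)_y<j+1&\ \Longrightarrow\ (\gamma^{-1}p,\gamma'^{-1}p)_q\le4D.
\end{aligned}
\end{equation}
Fix $\gamma\in B$. The elements $\gamma'\in B$ violating the first hypothesis lie in $A(\gamma,v,i+1,j)$, and those violating the second lie in $A(u,\gamma,i,j+1)$. By maximality, each of these two sets has at most
\[
\frac{\varphi(\lambda)}{\varphi(\lambda-1)}|B|=(1-\eta)|B|
\]
elements, where $\eta=(\lambda+1)^{-2}$.

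Call $(\gamma_1,\dots,\gamma_{2n})\in B^{2n}$ \emph{admissible} if $(\gamma_k,\gamma_{k+1})$ satisfies the first hypothesis of \eqref{eq:corner} for even $k$ and the second for odd $k$. There are at least $(\eta|B|)^{2n}$ admissible sequences. For such a sequence, put
\[
g_0=1,\qquad g_k=\gamma_1\gamma_2^{-1}\gamma_3\cdots\gamma_k^{\pm1},\qquad
z_k=\begin{cases}g_kp&k\text{ even},\\ g_kq&k\text{ odd}.\end{cases}
\]
By \eqref{eq:length} and \eqref{eq:corner}, Lemma \ref{lem:chain} applies to $z_0,\dots,z_{2n}$. Also $d(p,g_{2n}p)\le2n(\lambda+3D)$.

We bound the number of admissible sequences with a given product $g_{2n}=g$. Each $z_k$ is within $8D$ of a point of $[p,gp]$ at an integer distance $t_k$ from $p$, and we take $t_0=0$. By \eqref{eq:length}, $|t_{k+1}-t_k|$ differs from $\lambda$ by at most $19D$. So there are at most $(80D)^{2n}$ possibilities for $(t_k)$. Once $t_k$ is known, $z_k$ is confined to a ball of radius $8D$. This leaves at most $m(p)$ choices of $g_k$ for even $k$, and at most $m(q)$ for odd $k$. The $g_k$ determine the sequence. Consequently
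\[
(\eta|B|)^{2n}\le(80D)^{2n}\bigl(m(p)m(q)\bigr)^n\,\#\{g\in\Ga:d(p,gp)\le2n(\lambda+3D)\}.
\]
Taking $2n$-th roots and letting $n\to\infty$, we get
\[
|B|\le80D(\lambda+1)^2e^{\delta(\lambda+3D)}\bigl(m(p)m(q)\bigr)^{1/2}.
\]
Since $\delta<\sigma$, this implies \eqref{eq:goal}.
\end{proof}

\subsection{The thin part}
We use the following case of \cite[Corollary 1.7]{BGT}: for every $K'\geq 1$ there is $K$ such that every finite nonempty subset $A$ of a group with $|A^2|\le K'|A|$ is covered by at most $K$ right cosets of a virtually nilpotent subgroup.

The next proposition is our Margulis lemma. It is the only place where the bound on finite subgroups enters.

\begin{proposition}\label{prop:margulis}
There are constants $M_0>w(o)$ and $c>0$, and a locally constant equivariant map $x\mapsto E(x)$ defined on $U=\{w>M_0\}$, such that for each $x\in U$:
\begin{enumerate}
\item $E(x)$ is the limit set of an infinite elementary subgroup of $\Ga$;
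\item $w\ge c\,w(x)$ on the ray $[x,\xi)$, for every $\xi\in E(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ bound the orders of the finite subgroups of $\Ga$. Given $x\in X$, choose $z$ with
\begin{equation}\label{eq:z}
m(z)^{1/2}e^{-\sigma d(x,z)}\ge w(x)/2.
\end{equation}
Then
\begin{equation}\label{eq:good}
w(z)\le e^{\sigma d(x,z)}w(x)\le2m(z)^{1/2}.
\end{equation}
By Proposition \ref{prop:count}, the symmetric set $A=\{\gamma:d(z,\gamma z)\le r_0\}$ satisfies $|A^2|\le4C_0e^{2\sigma r_0}|A|$. So $A$ is covered by $K$ right cosets of a virtually nilpotent subgroup $H$, with $K$ independent of $x$. One of these cosets contains at least $|A|/K$ elements of $A$. Multiplying them on the right by the inverse of one of them, we obtain
\begin{equation}\label{eq:H}
|B|\ge m(z)/K,\qquad\text{where }B=\{h\in H:d(z,hz)\le2r_0\}.
\end{equation}
Call any pair $(z,H)$ with $H$ virtually nilpotent that satisfies \eqref{eq:z} and \eqref{eq:H} a \emph{witness} for $x$. We take $M_0>w(o)$ with $M_0^2\ge4KF$. If $w(x)>M_0$, then $|B|>F$, so $H$ is infinite. It is elementary because it contains no free group of rank two.

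Let $(z,H)$ and $(z',H')$ be witnesses for $x,x'\in U$ with $d(x,x')\le1$, and let $B,B'$ be the corresponding sets. Suppose that $\Lambda(H)\ne\Lambda(H')$. By \eqref{eq:elementary}, $H\cap H'$ is finite, so $|BB'|\ge|B||B'|/F$. Each $\gamma\in BB'$ satisfies $d(z,\gamma z')\le d(z,z')+4r_0$. Proposition \ref{prop:count} and \eqref{eq:good} give
\[
\frac{m(z)m(z')}{K^2F}\le4C_0\bigl(m(z)m(z')\bigr)^{1/2}e^{\sigma(d(z,z')+4r_0)}.
\]
Using $d(z,z')\le d(x,z)+1+d(x',z')$ and \eqref{eq:z}, we deduce that
\[
w(x)w(x')\le16C_0K^2Fe^{\sigma(4r_0+1)}.
\]
We enlarge $M_0$ so that this is impossible. Then $E(x)=\Lambda(H)$ does not depend on the witness and is locally constant. It is equivariant because witnesses can be translated by $\Ga$. This proves (1).

For (2), let $\xi\in\Lambda(H)$. Its stabilizer $H_\xi$ has index at most $2$ in $H$, so half of $B$ lies in one coset of $H_\xi$. Hence at least $m(z)/(2K)$ elements of $H_\xi$ move $z$ by at most $4r_0$. These elements move each $y\in[z,\xi)$ by at most $4r_0$. Proposition \ref{prop:count} therefore gives
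\[
C_0e^{4\sigma r_0}w(y)^2\ge\frac{m(z)}{2K}\ge\frac{w(x)^2}{8K}\qquad(y\in[z,\xi)).
\]
For $y\in[x,z]$ we have $w(y)\ge m(z)^{1/2}e^{-\sigma d(y,z)}\ge w(x)/2$. Since $[x,\xi)$ lies in the $D$-neighborhood of $[x,z]\cup[z,\xi)$, assertion (2) follows.
\end{proof}

\subsection{Test functions}
Proposition \ref{prop:count} gives a uniform bound only where $w$ is bounded. We therefore construct functions that are locally constant where $w$ is large.

Fix $M\ge1$ and a point $x$ with $w(x)\le M$. By \eqref{eq:strong}, the formula
\[
\rho(y,y')=e^{-(y,y')_x}\ \ (y\ne y'),\qquad\rho(y,y)=0
\]
defines a metric on $X$. For $L>M_0$, the \emph{$L$-thin sets} are the nonempty sets of the form $\{y:w(y)\ge L,\ E(y)=E\}$. They partition $\{w\ge L\}$. The next lemma says that they are small and far apart relative to their size.

\begin{lemma}\label{lem:separation}
Given $Q,\varepsilon>0$, there is $L>M_0$, depending on $M$ but not on $x$, with the following property. One can assign to each $L$-thin set $T$ a number $r_T\in(0,\varepsilon]$ such that $\diam_\rho T\le r_T$ and
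\[
\rho(T,T')\ge Q\min\{r_T,r_{T'}\}\qquad\text{for }T\ne T'.
\]
\end{lemma}

\begin{proof}
Choose $\Delta>7D$ with $e^{D-\Delta}\le\varepsilon$ and $e^{\Delta/2-D}\ge Q$. Choose $L>M_0$ with $cLe^{-\sigma(D+\Delta)}>\max\{M,M_0\}$.

For an $L$-thin set $T$, let $\widehat T$ be the union of the geodesic segments with endpoints in $T$. If $y,y'\in T$ and $\xi\in E(y)=E(y')$, then $[y,y']$ lies within $D$ of $[y,\xi)\cup[y',\xi)$. By Proposition \ref{prop:margulis}(2), we have $w>\max\{M,M_0\}$ on the closed $\Delta$-neighborhood of $\widehat T$. This neighborhood is connected, so $E$ is constant on it. It follows that
\begin{equation}\label{eq:apart}
h_T:=d(x,\widehat T)\ge\Delta,\qquad d(\widehat T,\widehat{T'})\ge2\Delta\quad(T\ne T').
\end{equation}
Put $r_T=e^{D-h_T}\le\varepsilon$. By (H2), $\diam_\rho T\le r_T$.

We claim that for $y\in T$ and $u\in[x,y]$,
\begin{equation}\label{eq:enter}
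d(u,\widehat T)\le\max\{h_T-d(x,u),0\}+3D.
\end{equation}
Since $d(x,y)\ge h_T$, it suffices to treat the case $d(x,u)\ge h_T$. Pick $p\in\widehat T$ with $d(x,p)\le h_T+D$. By (H1), $[p,y]$ lies within $D$ of $\widehat T$, and $u$ is within $D$ of $[p,y]$ or of $[x,p]$. In the first case $d(u,\widehat T)\le2D$, and in the second $d(u,p)\le3D$. This proves \eqref{eq:enter}.

Now let $T\ne T'$ with $h_T\le h_{T'}$, and let $y\in T$ and $y'\in T'$. Put $t=h_{T'}-\Delta/2$, and suppose that $(y,y')_x\ge t$. The points at distance $t$ from $x$ on $[x,y]$ and $[x,y']$ are then at most $D$ apart. By \eqref{eq:enter}, they lie within $\Delta/2+3D$ of $\widehat T$ and $\widehat{T'}$ respectively. So $d(\widehat T,\widehat{T'})\le\Delta+7D$, contrary to \eqref{eq:apart}. Hence $\rho(y,y')\ge e^{-t}\ge Qr_{T'}$.
\end{proof}

We now collapse each thin set to a point. The argument that the resulting space does not degenerate is the one that bounds the dimension of a Cantor set from below by its Newhouse thickness \cite[Chapter 4]{PT}.

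\begin{proposition}\label{prop:test}
Let $\kappa=\theta-\sigma/2>0$. For each $M\ge1$ there is $C$ with the following property. If $w(x)\le M$ and $a\ne b$ are points with $(a,b)_x\le2D$, then some $(C,\kappa)$-test function $f$ centered at $x$ satisfies $f(b)-f(a)\ge1$.
\end{proposition}

\begin{proof}
Put $Q=\theta/(1-\theta)$. If $0<s\le t$ and $0\le r\le s/Q$, then by concavity
\begin{equation}\label{eq:concave}
(s+r+t)^\theta\le t^\theta+\theta t^{\theta-1}(1+1/Q)s\le s^\theta+t^\theta.
\end{equation}
Choose $\varepsilon>0$ with $2(Q\varepsilon)^\theta\le e^{-2D}/2$, and take $L$ from Lemma \ref{lem:separation}.

A \emph{chain} from $a$ to $y$ is a sequence $a=y_0,y_0',y_1,y_1',\dots,y_n,y_n'=y$ such that, for $1\le k\le n$, the points $y'_{k-1}$ and $y_k$ lie in a common $L$-thin set $T_k$. Its \emph{cost} is $\sum_{k=0}^n\ell_k^\theta$, where $\ell_k=\rho(y_k,y_k')$. Let $f_0(y)$ be the infimum of the costs of chains from $a$ to $y$. Then $f_0(a)=0$, and $f_0$ is constant on each $L$-thin set. Since $\rho^\theta$ is a metric,
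\begin{equation}\label{eq:holder}
|f_0(y)-f_0(y')|\le\rho(y,y')^\theta.
\end{equation}

We claim that $f_0(b)\ge e^{-2D}/2$. Take a chain from $a$ to $b$. If some $T_k$ occurs twice, we may delete the part of the chain between the two occurrences. So assume that the $T_k$ are distinct, and write $r_k=r_{T_k}$. Divide a real interval $I$ into consecutive subintervals of lengths
\[
Q\varepsilon,\ \ell_0,\ r_1,\ \ell_1,\ r_2,\ \dots,\ r_n,\ \ell_n,\ Q\varepsilon,
\]
and let $I_k$ be the one corresponding to $r_k$. By the triangle inequality for $\rho$, we have $|I|\ge\rho(a,b)$, and the distance between $I_k$ and $I_l$ is at least $\rho(T_k,T_l)\ge Q\min\{r_k,r_l\}$ for $k\neq l$. Moreover, $I_k$ is at distance at least $Q\varepsilon\ge Qr_k$ from the ends of $I$.

Remove the $I_k$ from $I$ in order of decreasing length. Removing $I_k$ splits one interval into two pieces, each of length at least $Qr_k$. By \eqref{eq:concave}, the sum of the $\theta$-th powers of the lengths of the remaining intervals never decreases. Thus
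\[
e^{-2D}\le\rho(a,b)^\theta\le|I|^\theta\le\sum_{k=0}^n\ell_k^\theta+2(Q\varepsilon)^\theta,
\]
which proves the claim.

Set $f=2e^{2D}f_0$, so that $f(b)-f(a)\geq 1$. It remains to check \eqref{eq:test}. Let $d(y,y')\le1$. If $w(y)\ge e^\sigma L$, then $w\geq L$ on each segment $\gamma[y,y']$. Each such segment lies in a single $L$-thin set, so $d_f(y,y')=0$.

Suppose instead that $w(y)<e^\sigma L$. We have $(\gamma y,\gamma y')_x\ge d(x,\gamma y)-1$. So \eqref{eq:holder} and Proposition \ref{prop:count} give
\[
d_f(y,y')^2\le C'\sum_{\gamma\in\Ga}e^{-2\theta d(x,\gamma y)}
\le C''ML\sum_{k\ge\lfloor\bar d(x,y)\rfloor}e^{(\sigma-2\theta)k}
\le C^2e^{-2\kappa\bar d(x,y)},
\]
where none of the constants depends on $x,a,b,y,y'$.
\end{proof}

Let $\overline Y$ be the closure in $X$ of the set $Y$ from Section \ref{sec:criterion}. It contains the rays from $o$ to limit points and the lines between limit points, since these are limits of segments with endpoints in $\Ga o$.

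\begin{corollary}\label{cor:thick}
For every $M$, the set $\{y\in\overline Y:w(y)\le M\}$ lies in a bounded neighborhood of $\Ga o$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:test}, the set $Z=\{x\in Y:w(x)\le M+1\}$ satisfies the hypothesis of Proposition \ref{prop:criterion} with $R_0=3D$. Indeed, $(a,b)_x\le 2D<d(x,a)$ forces $a\ne b$. The set in the statement lies in the closure of $Z$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Let $\xi$ be a limit point that is not conical. By Corollary \ref{cor:thick}, $w(c_\xi(t))\to\infty$. So a tail of $c_\xi$ lies in $U$, and $E$ takes a constant value $E_0$ on it. Let $V=\{y\in U:E(y)=E_0\}$, and let $P$ be the setwise stabilizer of $E_0$ in $\Ga$. The group $P$ has a finite orbit in $\partial_\infty X$, so it is elementary. It contains an infinite subgroup with limit set $E_0$, so $\Lambda(P)=E_0$ by \eqref{eq:elementary}. Put
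\[
\Sigma=\{y\in\overline Y\cap V:2M_0\le w(y)\le3M_0\}.
\]

\emph{Step 1: $\Sigma$ lies in the $R$-neighborhood of $Po$ for some $R$.}
By Corollary \ref{cor:thick}, there is a compact set $J\subset\{2M_0\le w\le3M_0\}$ with $\Sigma\subset\Ga J$. The locally constant map $E$ takes finitely many values on $J$. If $\gamma J$ meets $\Sigma$, then $\gamma^{-1}E_0$ is one of these values. Such elements $\gamma$ lie in finitely many cosets $P\gamma_1,\dots,P\gamma_k$, and Step 1 follows.

\emph{Step 2: if a ray in $V\cap\{w>3M_0\}$ ends at $\zeta\in\Lambda(\Ga)$, then $\zeta\in E_0$.}
The distance from $c_\zeta(t)$ to the given ray tends to $0$. So for all large $t$, the point $c_\zeta(t)$ lies in the open set $V\cap\{w>2M_0\}$. Choose $\gamma_no\to\zeta$. For a fixed large $t$ and all large $n$, the point of $[o,\gamma_no]$ at distance $t$ from $o$ lies in the same open set. Since $w(\gamma_no)=w(o)<M_0$, there is a first later point of this segment where $w=2M_0$. It belongs to $\Sigma$, and its Gromov product with $\gamma_no$ at $o$ is at least $t$. Letting $t$ and $n$ tend to infinity, we see that $\Sigma$ accumulates at $\zeta$. By Step 1, $\zeta\in\Lambda(P)=E_0$.

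\emph{Step 3: $\xi$ is bounded parabolic.}
Step 2, applied to a tail of $c_\xi$, gives $\xi\in E_0$. If $E_0$ had two points, $P$ would act cocompactly on the line joining them, and $\xi$ would be conical. So $E_0=\{\xi\}$ and $P$ is the stabilizer of $\xi$. It is infinite and has only one limit point, so it fixes no other point of $\partial_\infty X$.

Let $\zeta\in\Lambda(\Ga)\setminus\{\xi\}$. The line $(\zeta,\xi)$ lies in $\overline Y$. Its end at $\xi$ lies in $V$, and $w\to\infty$ along that end. If $w>3M_0$ on the whole line, then the line lies in $V$, and Step 2 gives $\zeta=\xi$, which is false. So the line has a last point with $w=3M_0$ in the direction of $\xi$, and this point is in $\Sigma$. By Step 1, there is $p\in P$ such that the line $(p^{-1}\zeta,\xi)$ passes within $R$ of $o$. Then $\rho_o(p^{-1}\zeta,\xi)\ge e^{-R}$. Thus $P$ acts cocompactly on $\Lambda(\Ga)\setminus\{\xi\}$, and $\Ga$ is geometrically finite.

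It remains to prove the assertions on measure and dimension. We have seen that $\{\xi\}$ is a value of $E$ for each non-conical limit point $\xi$. A locally constant map on the separable space $U$ has countably many values, so $\Lambda(\Ga)\setminus\Lambda_c(\Ga)$ is countable.

For an integer $k\geq 1$, let $O_k(\gamma)$ be the set of $\zeta\in\partial_\infty X$ such that $c_\zeta$ passes within $k$ of $\gamma o$. Its $\rho_o$-diameter is at most $e^{2k-d(o,\gamma o)}$. Each conical point lies, for some $k$, in $O_k(\gamma)$ for infinitely many $\gamma$. If $P_\Ga(\alpha,o)<\infty$, then $\sum_\gamma(\diam O_k(\gamma))^\alpha<\infty$ for each $k$, and so $\mathcal H^\alpha(\Lambda_c(\Ga))=0$. Hence $\mathcal H^\alpha(\Lambda(\Ga))=0$. Finally, the Bishop--Jones theorem gives
\[
\dim_{\mathcal H}\Lambda(\Ga)=\dim_{\mathcal H}\Lambda_c(\Ga)=\delta(\Ga).
\]
This completes the proof.\qed

\section{Proof of Theorem \ref{thm:structure}}

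One implication is Theorem \ref{thm:main}. Conversely, let $\Ga$ be geometrically finite, with $\delta(\Ga)<\sigma<2$. Then $\Ga$ is a geometrically finite convergence group on $\Lambda(\Ga)$. It therefore has finitely many conjugacy classes of maximal parabolic subgroups \cite{Tukia}, and it is hyperbolic relative to representatives of these classes; see \cite{Yaman} and \cite[Theorem 5.1]{Hruska}. These subgroups are finitely generated because $\Ga$ is \cite[Proposition 2.29]{Osin}.

\subsection{Parabolic subgroups}
We use the growth estimate of \cite[Section 4.1]{LW26}. Let $P$ be a maximal parabolic subgroup, with fixed point $\xi$ and a finite symmetric generating set. It preserves the horospheres at $\xi$. By comparison with $\HH^2$, each generator moves $c_\xi(t)$ by at most $Ce^{-t}$. Taking $t=\log n$, we see that every word of length at most $n$ moves $o$ by at most $2\log n+C$. So the word ball of radius $n$ in $P$ has $O(n^{2\sigma})$ elements.

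By Gromov's theorem \cite{Gromov}, $P$ is virtually nilpotent, and its degree of growth is less than $4$. A non-abelian, torsion-free, finitely generated nilpotent group has degree of growth at least $4$ \cite{Bass}. Hence $P$ is virtually abelian of rank at most $3$.

\subsection{Finite subgroups and finite presentation}
A relatively hyperbolic group has finitely many conjugacy classes of non-parabolic finite subgroups \cite[Lemma 3.1]{GL}. The finite subgroups of a finitely generated virtually abelian group have bounded order. So the finite subgroups of $\Ga$ have bounded order.

The group $\Ga$ is finitely presented relative to its peripheral subgroups \cite{Osin}, and these are finitely presented, so $\Ga$ is finitely presented. A finitely generated non-elementary subgroup of $\Ga$ satisfies the hypotheses of Theorem \ref{thm:main}, so it is geometrically finite, and the same argument applies to it. An elementary subgroup is geometrically finite by definition. It is finite, virtually cyclic or parabolic, and hence finitely presented.\qed

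\section{Proof of Theorem \ref{thm:confdim}}

Let $X$ be a Cayley graph of $G$, let $o=1$, and write $|y|=d(1,y)$. Let $\rho_1$ be a visual metric on $\partial_\infty X$, comparable to $e^{-\epsilon(\xi,\zeta)_1}$ for some $\epsilon>0$. The hypothesis means that there is a metric $\rho$ on $\partial_\infty X$ with two properties. The identity map from $\rho_1$ to $\rho$ is $\eta$-quasisymmetric for some $\eta$. Also, there are $Q<2$ and a finite Borel measure $\mu$ that gives every $\rho$-ball of radius $r\le\diam_\rho\partial_\infty X$ a mass comparable to $r^Q$. In this section, $C$ denotes constants that depend only on these data.

\subsection{The energy estimate}
This estimate is essentially that of \cite{BP}. Every $y\in X$ lies at a uniformly bounded distance from a bi-infinite geodesic. By (H1), we can therefore choose $\xi_y\in\partial_\infty X$ with $(y,\xi_y)_1\ge|y|-C$. For $g\in G$, let $B_g$ be the $\rho_1$-ball with center $\xi_g$ and radius $Ae^{-\epsilon|g|}$. We take $A$ so large that $\xi_y\in B_g$ whenever $d(y,g)\le2$. Put $r(g)=\diam_\rho B_g$.

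If $\zeta\in B_g$, then $g$ is at a bounded distance from the point at distance $|g|$ on a ray from $1$ to $\zeta$. So the balls $B_g$ with $|g|=n$ have overlap bounded independently of $n$. If $\zeta\in B_g$ and $\zeta'\notin B_g$, then $\rho(\xi_g,\zeta)\le\eta(1)\rho(\xi_g,\zeta')$. So $B_g$ contains an open $\rho$-ball of radius $r(g)/(2\eta(1))$. It follows that
\[
\sum_{|g|=n}r(g)^Q\le C\sum_{|g|=n}\mu(B_g)\le C.
\]
The boundary is uniformly perfect, so the identity map from $\rho_1$ to $\rho$ is H\"older continuous \cite[Corollary 11.5]{Heinonen}. Thus $r(g)$ decays exponentially in $|g|$. Since $Q<2$, there is $\kappa>0$ with
\begin{equation}\label{eq:tail}
\sum_{|g|\ge R}r(g)^2\le Ce^{-2\kappa R}\qquad\text{for all }R\in\R.
\end{equation}

\subsection{Quasiconvexity}
Let $\Ga<G$ be finitely generated, and let $Z$ be the set of vertices of $X$ that lie on geodesics between elements of $\Ga$. We check the hypothesis of Proposition \ref{prop:criterion}.

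Let $x\in Z$ with $d(x,\Ga)\ge R_0$, and let $a,b\in\Ga$ satisfy $(a,b)_x\le2D$. If $R_0$ is large enough, hyperbolicity gives $(\xi_{x^{-1}a},\xi_{x^{-1}b})_1\le C$. By compactness, $\rho(\xi_{x^{-1}a},\xi_{x^{-1}b})\ge c_0$ for a constant $c_0>0$ independent of $x,a,b$. Define
\[
f(y)=c_0^{-1}\rho(\xi_{x^{-1}a},\xi_{x^{-1}y}).
\]
Then $f(b)-f(a)\ge1$. Let $d(y,y')\le1$, and let $g$ be a vertex within distance $1$ of $y$. For every $\gamma\in\Ga$ we have
\[
|f(\gamma y)-f(\gamma y')|\le c_0^{-1}r(x^{-1}\gamma g).
\]
The elements $x^{-1}\gamma g$ are distinct and have length at least $\bar d(x,y)-1$. So \eqref{eq:tail} gives $d_f(y,y')\le Ce^{-\kappa\bar d(x,y)}$.

By Proposition \ref{prop:criterion}, $Z$ lies in a bounded neighborhood of $\Ga$; that is, $\Ga$ is quasiconvex. Quasiconvex subgroups of $G$ are hyperbolic, hence finitely presented, so $G$ is coherent.\qed

\end{document}
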